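\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\newcommand{\avol}{\widehat{\vol}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Obar}{\overline{\mathcal{O}}}

\title{Torsion Values of Sections of Semiabelian Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11G50 (primary), 11G10, 14G40, 14K15}

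\begin{document}

\begin{abstract}
We prove the relative Manin--Mumford conjecture for semiabelian schemes, corrected for Ribet sections, with no restriction on the dimension of the base, the abelian part or the toric part. Thus the phenomenon behind Bertrand's counterexample is the only way in which Pink's original statement fails.
\end{abstract}

\maketitle

\section{Introduction}

In \cite[Conjecture 6.2]{Pink}, Pink proposed a Manin--Mumford conjecture for families of semiabelian varieties: a subvariety that generates the family and has a Zariski dense set of torsion points should have dimension at least that of the fibres. For abelian schemes, this was proven by Gao and Habegger \cite{GH}, after a series of works beginning with Masser and Zannier \cite{MZ}. For semiabelian schemes, Bertrand \cite{Bertrand} showed that it is false. His example rests on a construction of Jacquinot and Ribet \cite{JR}, which produces sections that are torsion whenever their projection to the abelian part is. These Ribet sections are special subvarieties of a mixed Shimura variety \cite{BE}, and one expects that there is no other obstruction. In this article, we confirm this expectation.

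Bertrand, Masser, Pillay and Zannier \cite{BMPZ} settled the case of one-parameter families of semiabelian surfaces over $\IQbar$; see also \cite{BSch} for a Zilber--Pink statement in this setting. Constant families are covered by Hindry's theorem \cite{Hindry}. To our knowledge, the problem has remained open for non-split families of arbitrary dimension.

Our result requires some notation. Let $S$ be a smooth irreducible complex variety, let
\[
1 \longrightarrow \Gm^t \longrightarrow G \longrightarrow A \longrightarrow 0
\]
be an extension of an abelian scheme $A/S$ of relative dimension $g$, and let $\sigma \in G(S)$ be a section with image $p \in A(S)$. We say that $p$ \emph{generates} $A$ if $\IZ p$ is Zariski dense in the generic fibre. This can always be arranged by shrinking $S$, replacing $\sigma$ by a multiple and $A$ by an abelian subscheme. A \emph{torsion component} of $\sigma$ is an irreducible component of one of the closed sets $\{ s \in S \mid n\sigma(s)=0\}$, $n \geq 1$.

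The push-out of $G$ along a character $\chi \in \IZ^t = \Hom(\Gm^t,\Gm)$ is classified by a section $q_\chi$ of the dual abelian scheme $A^\vee$. The image of $\sigma$ in this push-out is a trivialization $\sigma_\chi$ of $(p,q_\chi)^\ast \cP$, where $\cP$ is the Poincar\'e bundle. If a homomorphism $f: A \rightarrow A^\vee$ is antisymmetric (i.e., $f^\vee=-f$), then $(\mathrm{id},f)^\ast \cP$ is symmetric and algebraically trivial on the fibres. Its square has hence a unique trivialization $\varepsilon_f$ compatible with the rigidification. We call $\chi$ a \emph{Ribet character} if, on the geometric generic fibre, there exist an integer $m \geq 1$ and an antisymmetric $f$ such that
\begin{equation} \label{eq:ribet}
m q_\chi = f(p) \quad \text{and} \quad \sigma_\chi^{\otimes 2m} = \varepsilon_f(p).
\end{equation}
As $\varepsilon_{f+f'}=\varepsilon_f \otimes \varepsilon_{f'}$, the Ribet characters form a subgroup of $\IZ^t$.

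\begin{theorem} \label{thm:main}
Assume that $p$ generates $A$, and let $r$ be the rank of the group of Ribet characters. Every torsion component of $\sigma$ has codimension at most $g+t-r$, and the union of those of smaller codimension is not Zariski dense in $S$. In particular, if $\sigma(s)$ is torsion for a Zariski dense set of $s \in S(\IC)$, then
\[
\dim S \geq g+t-r.
\]
\end{theorem}

For $t=0$ the last inequality is the theorem of Gao and Habegger, which we use. In Pink's formulation, we obtain the following.

\begin{corollary} \label{cor:pink}
Let $G$ be a semiabelian scheme over an irreducible complex variety $S$, and let $X \subseteq G$ be an irreducible subvariety such that $\bigcup_n [n]X$ is Zariski dense in $G$. Write $\rho$ for the rank of the group of antisymmetric homomorphisms $B \rightarrow B^\vee$, where $B$ is the abelian part of the geometric generic fibre. If the torsion points are Zariski dense in $X$, then
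\[
\dim X \geq \dim(G/S) - \rho.
\]
In particular, Pink's inequality holds without correction if $\End(B) \otimes \IQ$ is a totally real field.
\end{corollary}

Theorem \ref{thm:main} is derived in Section \ref{sec:proof} from the two lemmas stated at the beginning of Section \ref{sec:relations}. The main difficulty is that the canonical height of the toric part does not in general come from a nef line bundle, so that the equidistribution theorem of Yuan and Zhang \cite{YZ} is not applicable. For a single semiabelian variety, K\"uhne \cite{Kuehne} overcame this by an asymptotic rescaling, and Balla\"y and Sombra \cite{BSom} showed that what makes such an argument work is a uniform bigness property. We establish this property in families, starting from a single suitable torsion point. We then compare the limit measures attached to different sets of characters. The idea of comparing limit measures goes back to Ullmo \cite{Ullmo} and Zhang \cite{Zhang}, and was used for families of elliptic curves by DeMarco and Mavraki \cite{DM}.

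\textbf{Notations and conventions.} We regard $\IQbar$ as a subfield of $\IC$. The word ``dense'' refers to the Zariski topology. A sequence in $S(\IQbar)$ is \emph{generic} if each proper closed subset contains only finitely many of its terms. A \emph{torsion point of $\sigma$} is a point of a torsion component, and it is \emph{isolated} if it is itself a torsion component. We write $d = \dim S$.

\section{Preliminaries}

\subsection{Betti coordinates} \label{sub:betti}

Over a small ball in $S(\IC)$, we choose a holomorphic trivialization $\Lie G = \IC^g \times \IC^t$ in which the torus has Lie algebra $0 \times \IC^t$ with the usual exponential. We also choose holomorphic periods $\lambda_1,\dots,\lambda_{2g}$ of $G$ lifting a basis of the periods of $A$, and a holomorphic logarithm $\ell$ of $\sigma$. There are unique real-analytic functions $b$ and $z$, with values in $\IR^{2g}$ and $\IC^t$, such that
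\begin{equation} \label{eq:betti}
\ell(s) = \sum_{j=1}^{2g} b_j(s) \lambda_j(s) + (0,z(s)).
\end{equation}
We call the fibres of $b$ the \emph{leaves}. By \eqref{eq:betti}, they are complex analytic sets and $z$ is holomorphic on each of them. We have $np(s)=0$ if and only if $nb(s) \in \IZ^{2g}$, and $n\sigma(s)=0$ if and only if in addition $nz(s) \in 2\pi i \IZ^t$.

The vector $u(s)=\mathrm{Re}\, z(s)$ is the image of $\sigma(s)$ under the unique continuous homomorphism $G_s(\IC) \rightarrow \IR^t$ that extends the coordinatewise $\log|\cdot|$ on the torus. Hence $u$ is a real-analytic function on all of $S(\IC)$, and it vanishes at the torsion points of $\sigma$. For $\chi \in \IR^t$ we set $z_\chi = \langle \chi, z \rangle$ and $u_\chi = \langle \chi, u \rangle$.

\subsection{The abelian case} \label{sub:abelian}

We use \cite[Theorem 1.1]{GH} in the following form: if a section generates an abelian scheme of relative dimension $g$ and has dense torsion points, then the base has dimension at least $g$.

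Assume that $S$ is affine and contains a family of irreducible $e$-dimensional subvarieties $W$ with dense union. On each $W$, some $e$ of the coordinates of a fixed affine embedding are algebraically independent. Passing to a subfamily with dense union, we thus find regular functions $x_1,\dots,x_e$ on $S$ such that
\begin{equation} \label{eq:dominant}
(x_1,\dots,x_e): W \longrightarrow \mathbb{A}^e \text{ is dominant for every $W$ in the family.}
\end{equation}

\begin{lemma} \label{lem:abelian}
If $p$ generates $A$, then the union of the torsion components of $p$ of dimension $>d-g$ is not dense in $S$.
\end{lemma}

\begin{proof}
We may assume that $S$ is affine. Suppose that the torsion components of dimension $e$ have dense union, and take $x_1,\dots,x_e$ as in \eqref{eq:dominant}. Choose pairwise non-isogenous elliptic curves $E_1,\dots,E_e$ over $\IQbar$ in Weierstrass form, none of them isogenous to a factor of the geometric generic fibre of $A$. On a finite cover of $S$, there is a section $P_i$ of $E_i$ with abscissa $x_i$. It is non-constant, hence non-torsion. Every abelian subvariety of the generic fibre of $A \times E_1 \times \dots \times E_e$ is a product, so $(p,P_1,\dots,P_e)$ generates this abelian scheme. By \eqref{eq:dominant}, the points at which every $x_i$ is the abscissa of a torsion point of $E_i$ are dense in each $W$. The theorem of Gao and Habegger now gives $d \geq g+e$.
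\end{proof}

\subsection{Adelic line bundles} \label{sub:adelic}

In the rest of this section, $S$ is quasi-projective and all data are defined over a non-real number field $K \subset \IC$. We use adelic line bundles on $S$ with rational coefficients, in the sense of \cite{YZ}, and write them additively. An adelic line bundle $\ov L$ has a geometric part $\wt L$ and a height function $h_{\ov L}$ on $S(\IQbar)$. It is \emph{integrable} if it is a difference of nef ones. Its curvature on $S(\IC)$ is denoted by $c_1(\ov L)$.

Let $\varphi$ be a smooth real function on $S(\IC)$ that is constant outside a compact set. It defines a metric $\Obar(\varphi)$ on the trivial bundle, which we normalize so that $h_{\Obar(\varphi)}(x)$ is the mean value of $\varphi$ on the $\Gal(\IQbar/K)$-orbit of $x$. We write $\ov M \preceq \ov L$ if a positive multiple of $\ov L - \ov M$ has a non-zero effective section. In this case $h_{\ov M} \leq h_{\ov L}$ on a dense open set. The following facts are found in \cite[Sections 4.1 and 5.1--5.4]{YZ}; for (A5) see also \cite{Guo}.

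\begin{enumerate}
\item[(A1)] If $\ov L_1,\dots,\ov L_d$ are nef, and if $\ov M$ is nef or $0 \preceq \ov M$, then $\ov L_1 \cdots \ov L_d \cdot \ov M \geq 0$.
\item[(A2)] If $\ov L$ and $\ov M$ are nef, then
\[
\vol(\wt L - \wt M) \geq \wt L^d - d\, \wt L^{d-1} \cdot \wt M, \qquad
\avol(\ov L - \ov M) \geq \ov L^{d+1} - (d+1)\, \ov L^{d} \cdot \ov M,
\]
with equality for $\ov M=0$.
\item[(A3)] If $\vol(\wt L)>0$, then $0 \preceq \ov L + \Obar(c)$ for some constant $c>0$.
\item[(A4)] If $\avol(\ov L)>0$, then every generic sequence $(x_j)$ satisfies
\[
\liminf_{j} h_{\ov L}(x_j) \geq \frac{\avol(\ov L)}{(d+1)\vol(\wt L)}.
\]
\item[(A5)] If $\ov L_1,\dots,\ov L_d$ are integrable, then $c_1(\ov L_1) \cdots c_1(\ov L_d)$ is a finite signed measure on $S(\IC)$ of total mass $\wt L_1 \cdots \wt L_d$. The integral of $\varphi$ against it is $\ov L_1 \cdots \ov L_d \cdot \Obar(\varphi)$.
\end{enumerate}

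\subsection{Canonical metrics} \label{sub:canonical}

A symmetric rigidified line bundle $L$ on an abelian scheme over $S$ has a unique adelic extension with $[2]^\ast \ov L = 4 \ov L$. It is integrable, and it is nef if $L$ is relatively ample \cite[Section 6.1]{YZ}. By uniqueness, these extensions are compatible with tensor products and with pull-backs along homomorphisms.

Fix a relatively ample such bundle $\Theta$ on $A$, and set $\ov P = p^\ast \ov\Theta$. The height $h_{\ov P}$ vanishes at the torsion points of $p$. The curvature $\omega = c_1(\ov P)$ is the Betti form, which is locally the pull-back along $b$ of a constant non-degenerate $2$-form on $\IR^{2g}$ (see \cite[Section 2]{DGH} and \cite[Section 6.2]{YZ}). Consequently,
\begin{equation} \label{eq:omega}
\omega^{g+1}=0 \quad \text{and} \quad \omega^g = c \; db_1 \wedge \dots \wedge db_{2g} \text{ with a constant } c \neq 0.
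\end{equation}

The Poincar\'e bundle is symmetric on $A \times A^\vee$, and its rigidifications and its two partial group laws are isometries for $\ov\cP$. At each place $v$, the logarithm of the norm is therefore a homomorphism on the fibres of the push-out of $G$ along $\chi$. It follows that $\log \|\sigma_\chi\| = u_\chi$ on $S(\IC)$, and that
\begin{equation} \label{eq:normone}
\|\sigma_\chi(x)\|_v = 1 \quad \text{for all places $v$ and all torsion points $x \in S(\IQbar)$ of $\sigma$.}
\end{equation}
For the same reason, $\varepsilon_f$ has norm one. The archimedean statements hold equally for data defined over $\IC$. In particular, $u_\chi=0$ for every Ribet character $\chi$.

Let $\ov D_\chi$ be the adelic divisor of the section $\sigma_\chi$ of $(p,q_\chi)^\ast\ov\cP$. Its underlying divisor on $S$ is zero and its Green functions are $-\log\|\sigma_\chi\|_v$. The polarization of $\Theta$ maps some $q' \in A(S)$ to a multiple $Nq_\chi$ with $N \geq 1$. Set $\ov Q_\chi = q'^\ast \ov\Theta$. For positive integers $a_1,a_2$, the theorem of the cube gives
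\[
(a_1 p \pm a_2 q')^\ast \ov\Theta = a_1^2\, \ov P + a_2^2\, \ov Q_\chi \pm a_1a_2N\, \ov D_\chi.
\]
The left-hand side is nef, and so are $\ov P$ and $\ov Q_\chi$. We infer that
\begin{equation} \label{eq:nef}
a \ov P + a^{-1} \ov Q_\chi \pm \ov D_\chi \ \text{ is nef for every rational } a>0.
\end{equation}

\section{Linear Relations between Logarithmic Norms} \label{sec:relations}

The two lemmas below carry the weight of the proof. In both, $S$ is affine, all data are defined over $\IQbar$, and $p$ generates $A$.

\begin{lemma} \label{lem:relations}
If the isolated torsion points of $\sigma$ are dense in $S$, then the group $\{\chi \in \IZ^t \mid u_\chi = 0\}$ has rank $g+t-d$.
\end{lemma}

\begin{lemma} \label{lem:ribet}
If the torsion points of $\sigma$ are dense in $S$, then every $\chi \in \IZ^t$ with $u_\chi=0$ is a Ribet character.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:relations}]
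By Lemma \ref{lem:abelian}, the integer $k=d-g$ is non-negative. If $d=0$, then $g=0$ and $u=0$, so we may assume $d \geq 1$. For a tuple $I=(\chi_1,\dots,\chi_k)$ of characters, write $z_I=(z_{\chi_1},\dots,z_{\chi_k})$ and $u_I = \mathrm{Re}\, z_I$. We say that $I$ is \emph{transversal at} $y \in S(\IC)$ if $u_I(y)=0$ and the map $(b,z_I)$ to $\IR^{2g} \times \IC^k$ is a local diffeomorphism at $y$. The argument has five steps.
\begin{enumerate}
\item[Step 1.] We find a tuple $I$ that is transversal at some point.
\item[Step 2.] With any such $I$ we associate a measure $\nu_I$ and a family of nef adelic line bundles, which is uniformly big.
\item[Step 3.] We show that generic torsion points equidistribute with respect to $\nu_I$.
\item[Step 4.] Varying $I$, we obtain $t-k$ independent real linear relations between the components of $u$.
\item[Step 5.] We show that the space of these relations is defined over $\IQ$.
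\end{enumerate}

\textit{Step 1.} By Lemma \ref{lem:abelian}, there is an isolated torsion point $x_0$ of $\sigma$ such that the leaf through $x_0$ has dimension at most $k$ at $x_0$. On this leaf, $x_0$ is an isolated zero of $z-z(x_0)$. We choose $\chi_1,\dots,\chi_k \in \IZ^t$ successively so that $z_{\chi_i}-z_{\chi_i}(x_0)$ vanishes on no positive-dimensional component of the germ cut out on the leaf by its predecessors. This is possible since each choice only has to avoid finitely many proper linear subspaces. Let $\pi: \IC^g \times \IC^t \rightarrow \IC^g \times \IC^k$ be the map $(\mathrm{id},\chi_1,\dots,\chi_k)$, and consider the holomorphic function
\[
\Phi(s;\beta,\theta) = \pi\Big(\ell(s) - \sum_{j} \beta_j \lambda_j(s)\Big) - (0,i\theta) \in \IC^d, \qquad (\beta,\theta) \in \IC^{2g} \times \IC^k.
\]
For the real parameter $(\beta_0,\theta_0)=(b(x_0),\mathrm{Im}\, z_I(x_0))$, it has an isolated zero at $s=x_0$.

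The differential of $\Phi$ in $(\beta,\theta)$ is surjective, so $\{\Phi=0\}$ is a complex manifold of dimension $2g+k$. Near $(x_0;\beta_0,\theta_0)$, its projection to $\IC^{2g+k}$ is a finite branched covering of a neighbourhood of $(\beta_0,\theta_0)$. The branch locus is a proper analytic subset, and hence it does not contain all real points of this neighbourhood. We obtain a zero $(y;\beta,\theta)$ of $\Phi$ with $(\beta,\theta)$ real at which $\partial \Phi/\partial s$ is invertible. Then $b(y)=\beta$ and $z_I(y)=i\theta$, so $u_I(y)=0$. Differentiating \eqref{eq:betti}, we see that a tangent vector at $y$ killed by $db$ and $dz_I$ is killed by $\partial \Phi/\partial s$. Thus $I$ is transversal at $y$.

\textit{Step 2.} Let now $I$ be any tuple that is transversal at some point $y$, and choose $K$ as in Section \ref{sub:adelic}. Lemma \ref{lem:max} below provides adelic divisors $|\ov D_\chi| = \max(\ov D_\chi,-\ov D_\chi)$, whose Green functions are $\big|\log\|\sigma_\chi\|_v\big|$. For rational $a \geq 1$, we set
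\[
\ov T = \sum_{i=1}^k |\ov D_{\chi_i}|, \qquad \ov Q = k\sum_{i=1}^k \ov Q_{\chi_i}, \qquad \ov L_a = a \ov P + a^{-1} \ov Q + \ov T.
\]
If $k=0$, then $\ov L_a = a\ov P$ is nef. Otherwise $\ov L_a$ is the sum of the terms $(a/k)\ov P + (k/a) \ov Q_{\chi_i} + |\ov D_{\chi_i}|$, each of which is nef by \eqref{eq:nef} and Lemma \ref{lem:max}. In particular, $\ov T$ is integrable.

Define $\nu_I = \omega^g \wedge c_1(\ov T)^k$. When we expand $c_1(\ov L_a)^d$, the terms containing $\omega^{g+1}$ vanish by \eqref{eq:omega}, and the others are finite signed measures by (A5). Therefore
\begin{equation} \label{eq:limit}
a^{-g}\, c_1(\ov L_a)^d \longrightarrow \binom{d}{g} \nu_I \quad (a \rightarrow \infty)
\end{equation}
in total variation, and $\nu_I$ is a finite positive measure. We claim that near $y$
\begin{equation} \label{eq:local}
\nu_I = c \, |db \wedge d\,\mathrm{Im}\, z_I| \quad \text{on the submanifold } \{u_I=0\},
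\end{equation}
with a constant $c>0$, and that $\nu_I$ vanishes off this submanifold. Indeed, $c_1(\ov T)$ is a positive multiple of $\sum_i dd^c|u_{\chi_i}|$. Approximate the absolute value uniformly by smooth convex functions $\psi$ with $|\psi'| \leq 1$. The forms $dd^c \psi(u_{\chi_i})$ are locally bounded below, uniformly in $\psi$, so their products converge by the theorem of Bedford and Taylor. By \eqref{eq:omega}, the product of $\omega^g$ with a smooth form depends only on the restriction of that form to the leaves. On each leaf near $y$, the functions $z_{\chi_i}$ are holomorphic coordinates with real parts $u_{\chi_i}$. The claim thus follows from the fact that $dd^c|\mathrm{Re}\, w|$ is a positive multiple of the Lebesgue measure on the imaginary axis. In particular, $\nu_I \neq 0$.

Write $V_a = \wt L_a^d$. By (A5) and \eqref{eq:limit}, the quotient $V_a/a^g$ has a positive limit. The same expansion gives $\wt L_a^{d-1} \cdot \wt Q = O(a^g)$. We can hence fix $a_0$ such that
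\[
V_{a} > d\, a^{-1}\, \wt L_{a}^{d-1} \cdot \wt Q \quad \text{for all } a \geq a_0.
\]
Let $\ov M$ be nef. For small rational $\epsilon>0$, (A2) shows that $\wt L_{a_0} - (a_0^{-1}\wt Q + \epsilon \wt M)$ has positive volume. By (A3), there are positive constants $c_1,c_2$, depending on $\ov M$, with
\begin{equation} \label{eq:big}
\ov M \preceq c_1 (a_0 \ov P + \ov T) + \Obar(c_2).
\end{equation}
The point is that $\ov Q$ no longer appears on the right.

\textit{Step 3.} Let $(x_j)$ be a generic sequence of torsion points of $\sigma$ in $S(\IQbar)$. We prove that their Galois orbits equidistribute with respect to $\mu_I = \nu_I/\nu_I(S(\IC))$.

We have $h_{\ov P}(x_j)=0$, and $h_{\ov T}(x_j)=0$ by \eqref{eq:normone}. Applying \eqref{eq:big} with $\ov M = \ov Q$, we find that $h_{\ov Q}(x_j) \leq c_3$ for some constant $c_3$ and all $j$. Together with (A2) and (A4), this gives
\begin{equation} \label{eq:small}
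h_{\ov L_a}(x_j) \leq c_3/a \quad \text{and} \quad 0 \leq \ov L_a^{d+1} \leq (d+1) V_a\, c_3/a \qquad (a \geq a_0).
\end{equation}

Let $\varphi \geq 1$ be a smooth function on $S(\IC)$ that is constant outside a compact set. If $\ov M_2$ is a large multiple of the Fubini--Study bundle of a projective model of $S$, then both $\ov M_2$ and $\ov M_1 = \ov M_2 + \Obar(\varphi)$ are nef. We apply \eqref{eq:big} to $\ov M = \ov M_1 + \ov M_2$. For $a \geq a_0$, the difference $\ov L_a - (a_0\ov P + \ov T)$ is nef. By (A1), replacing a factor $\ov M$ by $c_1 \ov L_a + \Obar(c_2)$ can therefore only increase an intersection number of nef bundles. For $1 \leq i \leq d$, we deduce with \eqref{eq:small} that
\[
\ov L_a^{d-i} \cdot \ov M_1^i \cdot \ov M_2 \leq \ov L_a^{d-i} \cdot \big(c_1 \ov L_a + \Obar(c_2)\big)^{i+1} = c_1^{i+1} \ov L_a^{d+1} + (i+1)c_1^i c_2 V_a \leq c_4 V_a,
\]
where $c_4$ does not depend on $a$. For rational $0<\tau<1$, we now apply (A2) to $\ov L_a + \tau \ov M_1$ and $\tau \ov M_2$. After discarding non-negative terms, we obtain
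\[
\frac{\avol(\ov L_a + \tau \Obar(\varphi))}{(d+1)V_a} \geq \frac{\tau}{V_a} \int \varphi \, c_1(\ov L_a)^d - c_5 \tau^2,
\]
where $c_5$ depends neither on $a$ nor on $\tau$. The right-hand side is positive for small $\tau$ because $\varphi \geq 1$. So (A4) and \eqref{eq:small} yield
\[
\liminf_j h_{\Obar(\varphi)}(x_j) \geq \frac{1}{V_a} \int \varphi \, c_1(\ov L_a)^d - c_5 \tau - \frac{c_3}{a\tau}.
\]
We let first $a \rightarrow \infty$ and then $\tau \rightarrow 0$. By \eqref{eq:limit}, the lower limit is at least $\int \varphi \, d\mu_I$. This inequality is unaffected by adding a constant to $\varphi$, so it holds for both $\varphi$ and $-\varphi$ whenever $\varphi$ is smooth with compact support. This proves the equidistribution.

Since generic sequences of torsion points exist, we draw two conclusions. First, $\mu_I$ is the same for all tuples $I$ that are transversal at some point. Second, its support lies in $\{u=0\}$, because all conjugates of the $x_j$ are torsion points.

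\textit{Step 4.} Take $I$ and $y$ from Step 1. We work in a small neighbourhood of $y$ that is a box in the coordinates $(b,z_I)$, and write $R$ for its submanifold $\{u_I=0\}$. By \eqref{eq:local} and Step 3, the whole vector $u$ vanishes on $R$.

Let $\chi \in \IZ^t$. On each leaf, $z_\chi$ is a holomorphic function of $z_I$. Its partial derivatives $\gamma_i = \partial z_\chi / \partial z_{\chi_i}$ are continuous on the box and holomorphic on the leaves. They are real on $R$, as $z_\chi$ is purely imaginary whenever $z_I$ is.

Fix $i$, and let $I'$ arise from $I$ by replacing $\chi_i$ with $n\chi_i+\chi$, where $n$ is an integer with $n+\gamma_i(y)>0$. On the leaves, the Jacobian determinant of $z_{I'}$ with respect to $z_I$ is $n+\gamma_i$. Since $u(y)=0$, the tuple $I'$ is transversal at $y$. Near $y$, the manifold $\{u_{I'}=0\}$ contains $R$ and has the same dimension, so the two agree. By \eqref{eq:local}, the measure $\nu_{I'}$ is there a constant multiple of $(n+\gamma_i)\nu_I$. But $\mu_{I'}=\mu_I$. After shrinking the box, each $\gamma_i$ is therefore equal to a real constant on $R$.

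A holomorphic function of $z_I$ that is constant on $\{\mathrm{Re}\, z_I=0\}$ is constant. Hence the $\gamma_i$ are constant on the box, and $z_\chi - \sum_i \gamma_i z_{\chi_i}$ is constant on each leaf. Its real part vanishes on $R$, which meets each leaf. We conclude that
\[
u_\chi = \gamma_1 u_{\chi_1} + \dots + \gamma_k u_{\chi_k}
\]
on the box, and thus on the connected manifold $S(\IC)$. (If $k=0$, then $R$ is the whole box and this reads $u_\chi=0$.) As $u_{\chi_1},\dots,u_{\chi_k}$ are linearly independent, the space
\[
C = \{ \chi \in \IR^t \mid u_\chi = 0 \}
\]
is a complement of $\IR\chi_1 \oplus \dots \oplus \IR\chi_k$ and has dimension $t-k=g+t-d$.

\textit{Step 5.} Choose a leaf in the box on which $nb \in \IZ^{2g}$ for some $n \geq 1$. It is an open piece of a $k$-dimensional torsion component $Y$ of $p$. The restriction of $n\sigma$ to $Y$ is a morphism $(w_1,\dots,w_t): Y \rightarrow \Gm^t$, which equals $\exp(nz)$ on the leaf. Since $z_I$ is a system of coordinates on the leaf, Step 4 shows that a vector $\chi=(\chi^{(1)},\dots,\chi^{(t)}) \in \IR^t$ lies in $C$ if and only if $z_\chi$ is constant on the leaf. This means that $\sum_j \chi^{(j)} dw_j/w_j=0$ on $Y$. On a normal projective model of $Y$, this is equivalent to $\sum_j \chi^{(j)} \mathrm{div}(w_j)=0$, which is a system of linear equations with integer coefficients. Hence $C \cap \IZ^t$ has rank $g+t-d$.
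\end{proof}

The next proof relies on the link between Ribet sections and Mumford--Tate groups that is explained in \cite{Bertrand, BE}.

\begin{proof}[Proof of Lemma \ref{lem:ribet}]
Pushing out along $\chi$, we may assume that $t=1$ and $u=0$. We write $q=q_\chi$. Let $H$ be the variation of mixed Hodge structures of the $1$-motive $[\IZ \rightarrow G]$, $1 \mapsto \sigma$. Its lattice at $s$ consists of the pairs $(v,n) \in \Lie G_s \times \IZ$ with $\exp(v)=n\sigma(s)$, and $F^0_s$ is the kernel of the projection $H_{s,\IC} \rightarrow \Lie G_s$. Thus $H$ has rank $2g+2$ and $F^0$ has rank $g+1$. The graded pieces are $\IZ$, $H_1(A)$ and $\IZ(1)=\IZ\delta$, where $\delta$ is the period of $\Gm$.

Passing to a finite \'etale cover of a dense open subset of $S$, we may assume that the algebraic monodromy group $\mathcal{N}$ of $H$ is connected, and that all endomorphisms of the geometric generic fibre of $A \times A^\vee$ are defined over $S$. Fix a point $s \in S(\IC)$ that is Hodge generic and lies over the generic point of $S/\IQbar$. By Andr\'e's normality theorem \cite[Theorem 1]{Andre}, which applies to families of $1$-motives, $\mathfrak{n} = \Lie \mathcal{N}$ is an ideal of the Lie algebra $\mathfrak{g}$ of the Mumford--Tate group of $H_s$. Both are mixed Hodge substructures of $\End(H_{s,\IQ})$.

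We first show that $W_{-2}\mathfrak{n}=0$. The equation $u=0$ says that a logarithm of $\sigma$ lies in the real span of the periods of $G$. Hence $F^0 \cap \ov{F^0} \neq 0$ at every point. On the universal covering, the condition $F^0_{s_1} \cap \ov{F^0_{s_2}} \neq 0$ is the vanishing of a determinant that is holomorphic in $s_1$ and antiholomorphic in $s_2$. It holds on the diagonal, and therefore everywhere. Consequently,
\begin{equation} \label{eq:meet}
\gamma F^0_s \cap \ov{F^0_s} \neq 0
\end{equation}
for all $\gamma$ in the monodromy group, and thus for all $\gamma \in \mathcal{N}(\IC)$. Suppose that $W_{-2}\mathfrak{n} \neq 0$. Then $\mathcal{N}(\IC)$ contains $\gamma_0: x \mapsto x + i\, n(x) \delta$, where $n: H_{s,\IC} \rightarrow \IC$ is the second projection. As $\ov{\gamma_0}=\gamma_0^{-1}$, condition \eqref{eq:meet} for $\gamma_0^2$ implies that $\gamma_0F^0_s$ contains a non-zero real vector $x$. Its image in $\Lie G_s$ equals $i\,n(x)\delta$ and lies in the real span of the periods. This forces $n(x)=0$. Then $x$ is a real linear relation between the periods of $G_s$, so $x=0$, a contradiction.

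Next, consider the Hodge substructures $U' = \Gr^W_{-1}\mathfrak{n} \subseteq U = \Gr^W_{-1}\mathfrak{g}$ of
\[
\Gr^W_{-1}\End(H_{s,\IQ}) = H_1(A_s,\IQ) \oplus \Hom(H_1(A_s,\IQ),\IQ(1)) = H_1(A_s \times A_s^\vee,\IQ).
\]
The Lie bracket of $(x,\xi)$ and $(x',\xi')$ is $\xi(x')-\xi'(x)$, which is the Riemann form of $\cP$ up to sign. Since $\mathfrak{n}$ is an ideal with $W_{-2}\mathfrak{n}=0$, the spaces $U$ and $U'$ are orthogonal for this form.

We claim that $U'$ projects onto $H_1(A_s,\IQ)$. Its image is $H_1(A'_s,\IQ)$ for an abelian subscheme $A' \subseteq A$. Let $H''$ be the quotient of $H_\IQ$ attached to $[\IZ \rightarrow A/A']$. On it, $\mathfrak{n}$ acts through $\mathfrak{n}/W_{-1}\mathfrak{n}$. This is the monodromy algebra of $A$, which is semisimple by Deligne's theorem. So the monodromy invariants of $H''$ surject onto $\Gr_0^W H''=\IQ$. By the theorem of the fixed part (see \cite{Andre}), they form a constant subvariation. As its weights are $0$ and $-1$, it contains a flat real vector in $F^0$ that maps to $1$. In other words, the image of $p$ in $A/A'$ has locally constant Betti coordinates. These are rational at a torsion point, so this image is a torsion section. As $p$ generates $A$, we get $A'=A$.

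By orthogonality, it follows that $U$ meets $0 \oplus H_1(A_s^\vee,\IQ)$ trivially. Hence $U=U'$ is the graph of an element of $\Hom(A_s,A_s^\vee) \otimes \IQ$. This element is antisymmetric because $U$ is isotropic. Now $H_s/W_{-2}H_s$ and the Cartier dual of $W_{-1}H_s$ combine to an extension of $\IQ$ by $H_1(A_s \times A_s^\vee,\IQ)$ with class $(p(s),\pm q(s))$, the sign depending on conventions. On its quotient by $U$, the algebra $W_{-1}\mathfrak{g}$ acts trivially. The Mumford--Tate group thus acts on this quotient through a reductive group, and the quotient splits. A multiple of $(p(s),\pm q(s))$ therefore lies on the abelian subvariety defined by $U$. Since $s$ is a generic point, we obtain $mq=f(p)$ for some $m \geq 1$ and some antisymmetric $f: A \rightarrow A^\vee$.

Finally, $\sigma_\chi^{\otimes 2m}$ and $\varepsilon_f(p)$ are trivializations of the same line bundle, and both have norm one on $S(\IC)$. Their quotient is hence a constant $\kappa$. Choose a point $x$ and $n \geq 1$ with $n\sigma(x)=0$. The $n^2$-th tensor powers of both trivializations at $x$ are then equal to the rigidification of $\cP^{\otimes 2}$ at $(np(x),nf(p(x)))=(0,0)$. Thus $\kappa^{n^2}=1$, and \eqref{eq:ribet} holds for the pair $(n^2m,n^2f)$.
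\end{proof}

It remains to supply the property of adelic divisors that was used in Step 2.

\begin{lemma} \label{lem:max}
Let $\ov D_1$ and $\ov D_2$ be adelic divisors with the same underlying divisor on $S$. There is an adelic divisor $\max(\ov D_1,\ov D_2)$ whose Green function at each place is the maximum of theirs. Its formation commutes with adding an adelic divisor. If $\ov D_1$ and $\ov D_2$ are nef, then so is $\max(\ov D_1,\ov D_2)$.
\end{lemma}

\begin{proof}
Choose a normal quasi-projective integral model $\mathcal{U}$ of $S$ over which both divisors are defined and on which they agree. Assume first that they are arithmetic divisors $(D_i,g_i)$ on a projective model of $\mathcal{U}$. After clearing denominators and a normalized blow-up outside $\mathcal{U}$, the fractional ideal $\mathcal{O}(D_1)+\mathcal{O}(D_2)$ equals $\mathcal{O}(D)$ for a Cartier divisor $D$. The divisors $E_i=D-D_i$ are effective and have disjoint supports. Hence $\ov D = (D,\max(g_1,g_2))$ is an arithmetic divisor with the required Green functions, and $\ov D - \ov D_i$ is effective.

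Suppose that $\ov D_1$ and $\ov D_2$ are nef. If $\phi_i$ is a local weight of $\ov D_i$ and $e_i$ is a compatible local equation of $E_i$, then $\max_i(\phi_i+\log|e_i|)$ is a local weight of $\ov D$. It is continuous and plurisubharmonic. Moreover, an integral curve on the model is not contained in both $E_1$ and $E_2$. If it is not contained in $E_i$, its degree for $\ov D$ is at least its degree for $\ov D_i$. So $\ov D$ is nef.

The operation $\max$ is monotone and commutes with adding a model divisor. It is therefore uniformly continuous for the boundary topology and extends to adelic divisors. By the above, it preserves limits of nef model divisors, that is, strongly nef divisors. If the $\ov D_i$ are merely nef, there is by definition a strongly nef $\ov M$ such that $n\ov D_i + \ov M$ is strongly nef for all $n \geq 1$ and $i=1,2$. Then $n\max(\ov D_1,\ov D_2)+\ov M$ is strongly nef for all $n$, as required.
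\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

We begin with the upper bound for the codimension. An irreducible component $Y$ of $\{np=0\}$ has codimension at most $g$, and $n\sigma$ restricts to a morphism $Y \rightarrow \Gm^t$. Its composite with a Ribet character $\chi$ has absolute value $\exp(nu_\chi)=1$ and is thus constant. So $Y$ is mapped into a coset of dimension $t-r$, and each component of $\{n\sigma=0\} \cap Y$ has codimension at most $t-r$ in $Y$.

For the main assertion, suppose that the torsion components of codimension $c$ have dense union. We have to show that $c \geq g+t-r$.

We first reduce to data over $\IQbar$. The data descend to a finitely generated extension of $\IQbar$. By spreading out, they are pulled back from a smooth irreducible variety $S_0$ over $\IQbar$ along a flat dominant morphism of schemes $S \rightarrow S_0$. By flatness, the generic point of a torsion component of $S$ maps to the generic point of a torsion component of $S_0$ of the same codimension. These components have dense union in $S_0$. Homomorphisms of abelian varieties do not change under extensions of algebraically closed fields, so the Ribet characters and the hypothesis on $p$ are the same for $S$ and $S_0$. We may therefore assume that everything is defined over $\IQbar$, and also that $S$ is affine.

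We now enlarge the torus so as to make the torsion points isolated. Set $e=d-c$. Choose a family of $e$-dimensional torsion components $W$ with dense union and functions $x_1,\dots,x_e$ as in \eqref{eq:dominant}. Subtracting algebraic constants, we can assume that the $x_i$ vanish at a point $s_0 \in S(\IQbar)$ where their differentials are linearly independent. Put
\[
S' = S \setminus \{x_1 \cdots x_e=0\}, \qquad G' = G|_{S'} \times \Gm^e, \qquad \sigma'=(\sigma,x_1,\dots,x_e).
\]
Let $W$ be a member of the family, say a component of $\{n\sigma=0\}$. It has a dense open subset that lies in $S'$, meets no other component of $\{n\sigma=0\}$, and is \'etale over $\mathbb{A}^e$. The points of this subset at which all $x_i$ are roots of unity are dense in $W$. They are isolated torsion points of $\sigma'$, because $G[n]$ is open and closed in $G[n']$ for every multiple $n'$ of $n$. Lemma \ref{lem:relations} therefore applies to $\sigma'$. It shows that the vectors $(\chi,m_1,\dots,m_e) \in \IZ^{t+e}$ with
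\[
u_\chi + m_1 \log|x_1| + \dots + m_e \log|x_e| = 0 \quad \text{on } S'(\IC)
\]
form a group of rank $g+t+e-d = g+t-c$. As $u_\chi$ is bounded near $s_0$, every such vector has $m_1=\dots=m_e=0$ and $u_\chi=0$. By Lemma \ref{lem:ribet}, its component $\chi$ is a Ribet character. Hence $r \geq g+t-c$, and Theorem \ref{thm:main} is proven.

\begin{proof}[Proof of Corollary \ref{cor:pink}]
We pull $G$ back to $X$ and let $\sigma$ be the tautological section. After passing to a finite \'etale cover of a smooth dense open subset of $X$, we are in the setting of Theorem \ref{thm:main}. The algebraic subgroups of a semiabelian variety do not change under extensions of algebraically closed fields. So the hypothesis on $X$ implies that $\sigma$ lies in no proper algebraic subgroup of the geometric generic fibre. In particular, $p$ generates $A$, and the homomorphism $f/m$ in \eqref{eq:ribet} is determined by $\chi$ and additive in $\chi$. If it vanishes, then $2m\chi$ extends to a character of the generic fibre of $G$ that is trivial on $\sigma$, whence $\chi=0$. Thus $r \leq \rho$, and the inequality follows from Theorem \ref{thm:main}. If $\End(B) \otimes \IQ$ is a totally real field, then the Rosati involution is trivial and $\rho=0$.
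\end{proof}

\end{document}
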